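\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{paralist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title{Well-Centered Meshes and Triangulations of the Torus\\
with Exponentially Fewer Than $2^{n}$ Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
K\"uhnel and Lassmann triangulated the $n$-dimensional torus with
$2^{n+1}-1$ vertices, and this number is known to be the minimum for
$n \le 3$. We show that it is not the minimum in high dimensions, where
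it can be improved by an exponential factor: the $n$-torus has a
triangulation with at most $2^{59n/60+o(n)}$ vertices, which is less than
$1.98^{n}$ for large $n$. The triangulation is a Delaunay triangulation of
a flat torus. The saving comes from a well-centered mesh in dimension $15$.
Because its circumcenters are interior to its simplices, the closed star of
a vertex meets few cells of the dual mesh. We turn this into conditions on
the edges of a layered point set, and then choose periods for which no two
neighbors of a vertex are identified.
\end{abstract}

\section{Introduction}

A \emph{triangulation of the $n$-torus} is a finite simplicial complex whose
underlying space is homeomorphic to $\RR^{n}/\ZZ^{n}$. Let $\mu(n)$ be the
least number of vertices in such a complex. In 1988 K\"uhnel and
Lassmann~\cite{KuLa1988} proved that
\begin{equation}\label{eq:KL}
\mu(n) \le 2^{n+1}-1 .
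\end{equation}
Equality is classical for $n=1$ and $n=2$. For $n=3$ it was a conjecture of
K\"uhnel, Lassmann, and Lutz that goes back to 1984, and it was recently
proved by Lee, Lim, and Nevo~\cite{LeLiNe2026}. Other triangulations with
exactly $2^{n+1}-1$ vertices have been found, for instance in dimension
$8$~\cite{DaGr2000}. There is also a structural reason to expect equality.
By a theorem of Voronoi~\cite{Voronoi1908}, if the Delaunay cells of a
lattice in $\RR^{n}$ are simplices, then each vertex has $2^{n+1}-2$
neighbors, so no simplicial quotient of such a mesh can beat~\eqref{eq:KL}.

To our knowledge, \eqref{eq:KL} has not been improved in any dimension, and
it has remained open whether it is always an equality. We refer
to~\cite{Lutz2005} for a survey of triangulations with few vertices. For
real projective space the exponential constructions were overtaken by
Adiprasito, Avvakumov, and Karasev~\cite{AdAvKa2022}, and the minimum is now
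known to be $\exp(n^{1/2+o(1)})$~\cite{FHMNV2026}. That construction takes
an antipodal quotient of a sphere and does not apply to the torus. In this
paper we show that \eqref{eq:KL} is strict, by an exponential factor, for
all large $n$.

Our argument has a parallel in the work of VanderZee, Hirani, Guoy, Zharnitsky, and
Ramos~\cite{VHGZR2013} on \emph{well-centered} simplices, those that contain
their circumcenters in their interiors. They express the position of a
circumcenter through balls and halfspaces, and they convert the resulting
inequalities into combinatorial restrictions on the one-ring of a vertex.
In their setting the restrictions force a vertex to have many edges. Here
a similar passage from circumcenters to one-rings serves to forbid edges.

Several ingredients are borrowed. The labeling of lattice points by
binary numbers is that of K\"uhnel and Lassmann. Staggering successive
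layers of a tiling is the idea of Lebesgue's brick pattern. Our nested
parity checks are in the manner of Construction~D for
lattices~\cite{BaSl1983}. The search for a tile with many simplices and few
vertices was suggested by the time--space tradeoff of Koivisto and
Parviainen~\cite{KoPa2010}, which rests on set systems with many maximal
chains and few members.

Throughout, the word triangulation is meant in the strict sense. In
particular, loops and multiple edges are not allowed. If they were, one
vertex would be enough in every dimension.

\section{Results}

The main result is the following.

\begin{theorem}\label{thm:main}
For every $n \ge 2$ there is a flat $n$-torus with a Delaunay triangulation
that is a simplicial complex on at most
\[
2^{\,59n/60 \,+\, O(n^{3/4}\sqrt{\log n}\,)}
\]
vertices. In particular, $\mu(n) < 1.98^{n}$ for all sufficiently large $n$.
\end{theorem}

Notation is fixed in Sec.~\ref{sec:notation}, and the proof occupies the
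three sections after it. Section~\ref{sec:conclusion} lists some questions
that remain.

Section~\ref{sec:overlay} takes place in dimension $15$. There
\begin{inparaenum}[(a)]
\item we bound the ways in which slightly shifted stars and dual cells of a
well-centered mesh can overlap (Prop.~\ref{prop:overlap}, the Overlap
Conditions), and
\item we show that two integer labels tell the possible overlaps apart
(Lemma~\ref{lemma:labels}).
In Sec.~\ref{sec:layers}
\item we build a point set from many copies of this $15$-dimensional space
and restrict its Delaunay edges (Prop.~\ref{prop:edges}, the Edge
Conditions).
In Sec.~\ref{sec:torus}
\item we find a period lattice that identifies no two points of any one-ring
(Prop.~\ref{prop:inject}), and
\item we count the vertices of the quotient (Prop.~\ref{prop:count}).
As a consequence,
\item $\RR^{n}$ has a periodic Delaunay triangulation in which every vertex
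has exponentially fewer neighbors than in Voronoi's theorem
(Cor.~\ref{cor:degree}).
\end{inparaenum}

\section{Definitions and Notation}
\label{sec:notation}

Let $\Lambda$ be a lattice of full rank in a Euclidean space. A set $Y$ is
\emph{$\Lambda$-periodic} if it is a nonempty union of finitely many cosets
of $\Lambda$. Two points of $Y$ are \emph{neighbors} if there is a point $p$
of the space such that both are nearest points of $Y$ to $p$. Every point is
its own neighbor. The \emph{one-ring} of $y \in Y$ is the set of its
neighbors. The convex hulls of the sets of nearest points are the
\emph{Delaunay cells}. They form a face-to-face polyhedral subdivision of
the space with vertex set $Y$. A \emph{Delaunay triangulation} is a
triangulation with vertex set $Y$ that refines this subdivision.

We write $[k]=\{1,\dots,k\}$. The basic space of the paper is the
$15$-dimensional space
\[
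V = \RR^{16}/\RR(1,\dots,1), \qquad
\langle v,v'\rangle = \sum_{i} v_{i}v'_{i}
 - \frac{1}{16}\Bigl(\sum_{i} v_{i}\Bigr)\Bigl(\sum_{i} v'_{i}\Bigr).
\]
A vector of $\RR^{16}$ and its class in $V$ are denoted by the same letter.
The coordinate vectors are $e_{i}$, and $\one_{S}=\sum_{i\in S}e_{i}$. Note
that
\[
|e_{i}|^{2}=\tfrac{15}{16}, \qquad |e_{i}-e_{h}|^{2}=2 \ \ (i\ne h), \qquad
\langle v,e_{i}-e_{h}\rangle = v_{i}-v_{h}.
\]
The \emph{oscillation} $\osc v=\max_{i,h}(v_{i}-v_{h})$ is a norm on $V$.

Let $L$ be the image of $\ZZ^{16}$ in $V$. We use three linear functionals
on $V$, all of them integral on $L$:
\[
\tau(v)=\sum_{i=1}^{15}(v_{i}-v_{16}), \qquad
z(v)=\sum_{i=1}^{15}2^{i-1}(v_{i}-v_{16}), \qquad
f(v)=\sum_{i=1}^{15}3^{i-1}(v_{i}-v_{16}).
\]
For an integer vector $d$ we have $\tau(d)\equiv\sum_{i=1}^{16}d_{i}
\pmod{16}$. The sublattice
\[
L_{0}=\{d\in L : \tau(d)\equiv 0 \pmod{16}\}
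\]
has index $16$ and contains every $e_{i}-e_{h}$. In the usual notation,
$L=A_{15}^{*}$ and $L_{0}=A_{15}$. By looking at the first nonzero term of
$f(d)$ modulo the next power of $3$, one sees that
\begin{equation}\label{eq:f}
0<|f(d)|<3^{15} \qquad\text{if } d\in L \text{ and } 0<\osc d\le 2 .
\end{equation}

Finally, we name three subsets of $L$ and one vector:
\begin{align*}
C&=\{\one_{S}: S\subseteq[15]\},\\
E&=\{d\in L:\osc d\le1\}=C\cup(-C),\\
F&=\{d\in L:\osc d\le 2,\ \text{and } d_{i}-d_{h}\le1 \text{ whenever } i>h\},\\
w&=(-15,-14,\dots,-1,120).
\end{align*}
The entries of $w$ are increasing and add up to zero, and $\osc w=135$.

\section{Overlaying a Well-Centered Mesh and Its Dual}
\label{sec:overlay}

We describe the geometry before turning to the inequalities. The hyperplanes
$v_{i}-v_{h}\in\ZZ$ cut $V$ into congruent simplices. This is the Coxeter
mesh of type $\widetilde{A}_{15}$; see~\cite[Ch.~21]{CoSl1999}. Its vertex
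set is $L$, and its edge vectors are the nonzero members of $E$. The closed
star of the origin is $\{\osc v\le1\}$. Each simplex has a symmetry that
permutes its vertices cyclically, so its circumcenter is its barycenter.
Hence the mesh is well-centered.

Two tilings of $V$ are attached to the mesh. The \emph{fine} tiles are the
Voronoi cells of $L$, which are the convex hulls of the circumcenters around
each vertex. The \emph{coarse} tiles are the Voronoi cells of a coset of
$L_{0}$, which are the closed stars of the vertices in that coset. A coarse
tile has $16$ times the volume of a fine one. Since the circumcenters are
interior to the simplices, each fine tile stays away from the boundary of
the star that contains it. A coarse tile therefore meets only the fine tiles
centered at its own vertices, and this remains true after a small shift.

We need these statements for points that are only approximately in a Voronoi
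cell. The proofs below do not depend on the description just given.

\begin{definition}
Let $M$ be $L$ or $L_{0}$, and let $\beta>0$. A vector $v\in V$ is
\emph{$\beta$-short for $M$} if $|v|^{2}\le|v-g|^{2}+\beta$ for all
$g\in M$. Equivalently,
\begin{equation}\label{eq:short}
2\langle v,g\rangle\le|g|^{2}+\beta \qquad\text{for all } g\in M .
\end{equation}
\end{definition}

\begin{lemma}[Circumcenter Margin]\label{lemma:margin}
If $v$ is $\beta$-short for $L_{0}$ or for $L$, then $\osc v\le1+\beta/2$.
If $v$ is $\beta$-short for $L$, then $\osc v\le 15/16+\beta$.
\end{lemma}
\begin{proof}
For the first claim take $g=e_{i}-e_{h}$ in~\eqref{eq:short}. For the second,
add the two inequalities obtained from $g=e_{i}$ and $g=-e_{h}$.
\end{proof}

The number $15/16$ is the oscillation of the circumcenter of a simplex at
the origin. Thus the second claim is the quantitative form of
well-centeredness.

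\begin{proposition}[Overlap Conditions]\label{prop:overlap}
Let $0<\beta\le10^{-3}$ and $|t|\le10^{-4}$, and let $M,M'\in\{L,L_{0}\}$.
Suppose that $v$ is $\beta$-short for $M$, that $v'$ is $\beta$-short for
$M'$, and that $v-v'=d+tw$ with $d\in L$. Then
\begin{enumerate}[(i)]
\item $\osc d\le2$;
\item if $M=L$ or $M'=L$, then $d\in E$;
\item if $t>\beta$ and $M=M'=L$, then $d\in C$;
\item if $t>\beta$, then $d\in F$.
\end{enumerate}
\end{proposition}
\begin{proof}
The number $\osc d$ is an integer, and
$\osc d\le\osc v+\osc v'+0.0135$. By Lemma~\ref{lemma:margin} the right side
is less than $3$, which gives (i). Under the hypothesis of (ii) it is at most
$31/16+3\beta/2+0.0135<2$, which gives (ii).

For (iii), apply \eqref{eq:short} to $v$ with $g=d$ and to $v'$ with $g=-d$.
Adding the two inequalities gives
$2\langle d+tw,d\rangle\le2|d|^{2}+2\beta$, that is,
\[
t\,\langle w,d\rangle\le\beta .
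\]
By (ii), either $d\in C$ or $d=-\one_{S}$ for a nonempty $S\subseteq[15]$.
In the second case $\langle w,d\rangle\ge1$, contradicting $t>\beta$.

For (iv), let $i>h$. Then $w_{i}-w_{h}\ge1$, so
\[
d_{i}-d_{h}\le\osc v+\osc v'-t(w_{i}-w_{h})\le2+\beta-t<2 .
\]
Together with (i), this shows that $d\in F$.
\end{proof}

\begin{remark}
Here is the source of the saving. Of two fine tilings in slightly different
positions, each tile of one meets at most $2^{15}$ tiles of the other,
because (iii) confines $d$ to a halfspace. A coarse tile meets $2^{16}-1$
fine tiles, so a fine tile meets about $2^{12}$ coarse tiles on average. The
geometric mean of these two numbers is about $2^{14}$, which is less than
$2^{15}$. The alignment of the tilings is essential. If two lattice tilings
of $V$ by convex bodies are placed at random, then the Brunn--Minkowski
inequality shows that the geometric mean of the two expected counts is at
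least $2^{15}$.
\end{remark}

The next lemma says that the possible overlaps can be recognized from the
values of $z$ and $\tau$.

\begin{lemma}\label{lemma:labels}
Let $d,d'\in L$ and $\lambda=d-d'$.
\begin{enumerate}[(i)]
\item If $d,d'\in C$, then $|z(\lambda)|<2^{15}$. If $d,d'\in E$, then
$|z(\lambda)|<2\cdot2^{15}$. In both cases $z(\lambda)=0$ implies
$\lambda=0$.
\item If $d,d'\in F$, then $|z(\lambda)|<3\cdot2^{15}$. If moreover
$z(\lambda)=0$ and $\tau(\lambda)\equiv0\pmod{16}$, then $\lambda=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By binary expansion, $z$ maps $C$ bijectively onto $\{0,\dots,2^{15}-1\}$,
and it maps $-C$ bijectively onto the negatives of these numbers. This proves
(i). For $d\in F$ we have $-1\le d_{i}-d_{16}\le2$, so
$-2^{15}<z(d)<2\cdot2^{15}$. This proves the bound in (ii).

Represent $d\in F$ by the integer vector whose least entry is $0$. Its
entries lie in $\{0,1,2\}$, and no $0$ precedes a $2$. Hence
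$d=\one_{[c]}+\one_{S}$ for some $0\le c\le16$ and $S\subseteq[16]$. Likewise
$d'=\one_{[c']}+\one_{S'}$. Exchanging $d$ and $d'$ if necessary, we assume
$c\ge c'$. Then $\lambda$ is represented by a vector
$(\lambda_{1},\dots,\lambda_{16})$ with entries in $\{-1,0,1,2\}$.

Suppose that $z(\lambda)=0$, that $\tau(\lambda)\equiv0\pmod{16}$, and that
this vector is not constant. With indices taken modulo $16$, put
\[
\xi_{i}=\frac{1}{2^{16}-1}\sum_{h=0}^{15}2^{15-h}\lambda_{i-h},
\qquad\text{so that}\qquad \lambda_{i}=2\xi_{i}-\xi_{i-1}.
\]
We have $\xi_{16}=\lambda_{16}+z(\lambda)/(2^{16}-1)=\lambda_{16}$. The
recurrence $\xi_{i-1}=2\xi_{i}-\lambda_{i}$ then shows that every $\xi_{i}$
is an integer. Each $\xi_{i}$ is also an average, with positive weights, of
all the entries of a nonconstant vector in $[-1,2]^{16}$. Therefore
$\xi_{i}\in\{0,1\}$. Finally,
$\sum_{i}\xi_{i}=\sum_{i}\lambda_{i}\equiv0\pmod{16}$, so the sixteen numbers
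$\xi_{i}$ are all equal. Then the $\lambda_{i}$ are all equal, a
contradiction. So the vector is constant, and $\lambda=0$ in $V$.
\end{proof}

\section{Local Combinatorial Properties of a Layered Point Set}
\label{sec:layers}

We now combine many copies of $V$. Fix integers $k\ge2$ and $s\ge1$. A point
of $V^{ks}$ is written $x=(x_{1},\dots,x_{s})$ with
$x_{a}=(x_{a,1},\dots,x_{a,k})\in V^{k}$. We call $x_{a}$ a \emph{layer} and
$x_{a,j}$ a \emph{block}. By convention $x_{0}=x_{s+1}=0$.

Each vertex of our triangulation will use the coarse tiling in about a
quarter of its blocks. The saving occurs in blocks where one end of an edge
is coarse and the other is fine, and there is a loss where both ends are
coarse. So neighbors should choose their coarse blocks almost independently.
To arrange this, the choice in each layer is made according to a color that
is computed from the earlier layers.

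Put
\[
P=3^{15}k,\qquad R=P^{s},\qquad \gamma=\sqrt{\frac{\ln(2R)}{k}},
\]
and
\[
\nu_{1}=\bigl\lceil(\tfrac{7}{16}+\gamma)k+2\log_{2}R\bigr\rceil,\qquad
\nu_{2}=\bigl\lceil(\tfrac{1}{16}+\gamma)k+2\log_{2}R\bigr\rceil .
\]
The next lemma supplies the sets of coarse blocks, together with a matrix
that is used in Sec.~\ref{sec:torus}.

\begin{lemma}\label{lemma:patterns}
There are sets $J(0),\dots,J(R-1)\subseteq[k]$ and a $\nu_{1}\times k$ matrix
$H$ with entries $0$ and $1$ that have the following properties. Here $H'$
consists of the first $\nu_{2}$ rows of $H$, $r\ne r'$, and $u\in\ZZ^{k}$.
\begin{enumerate}[(i)]
\item $|J(r)|\ge(\frac14-\gamma)k$.
\item If $u$ is supported on $J(r)\cup J(r')$ and $Hu\equiv0\pmod2$, then
$u\equiv0\pmod2$.
\item If $u$ is supported on $J(r)\cap J(r')$ and $H'u\equiv0\pmod{2^{e}}$
for some $e\ge1$, then $u\equiv0\pmod{2^{e}}$.
\end{enumerate}
\end{lemma}
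\begin{proof}
Put each $j$ into each $J(r)$ independently with probability $1/4$. Consider
the $R^{2}$ conditions given by (i) and by
\[
|J(r)\cup J(r')|\le(\tfrac7{16}+\gamma)k,\qquad
|J(r)\cap J(r')|\le(\tfrac1{16}+\gamma)k .
\]
By Hoeffding's inequality each fails with probability at most
$e^{-2\gamma^{2}k}=1/(4R^{2})$. So we can fix sets that satisfy all of them.

Now choose $H$ uniformly at random. A given set of $m$ columns of a uniform
binary matrix with $\nu$ rows is dependent modulo $2$ with probability less
than $2^{m-\nu}$. This is at most $R^{-2}$ for the columns of $H$ indexed by
$J(r)\cup J(r')$, and also for the columns of $H'$ indexed by
$J(r)\cap J(r')$. There are fewer than $R^{2}$ such sets of columns, so for
some $H$ every one of them is independent modulo $2$. This gives (ii) and the
case $e=1$ of (iii). The general case of (iii) follows by dividing $u$ by $2$
and using induction on $e$.
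\end{proof}

For $v\in V^{k}$ let $\ell(v)=\sum_{j}f(v_{j})$. The \emph{color} of
$x\in L^{ks}$ in layer $a$ is the integer
\[
r_{a}(x)=\sum_{b=1}^{a-1}P^{\,b-1}\bigl(\ell(x_{b})\bmod P\bigr)
\in\{0,\dots,R-1\}.
\]
Block $j$ of layer $a$ is \emph{coarse} for $x$ if $j\in J(r_{a}(x))$, and it
is \emph{fine} otherwise.

\begin{definition}
A point $x\in L^{ks}$ is a \emph{site} if
\begin{equation}\label{eq:site}
\tau(x_{a,j})\equiv\bigl\lfloor z(x_{a-1,j})/2^{11}\bigr\rfloor\pmod{16}
\qquad\text{for all } a\in[s] \text{ and } j\in J(r_{a}(x)).
\end{equation}
The set of sites is denoted by $X$.
\end{definition}

When $x_{1},\dots,x_{a-1}$ are given, the values of $x_{a}$ allowed
by~\eqref{eq:site} are called \emph{admissible}. They form a product of $k$
sets. The factor is $L$ for a fine block and a coset of $L_{0}$ for a coarse
block.

Next we shift the sites slightly and choose a metric. Put $\eta=10^{-4}/R$
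and $\beta=\eta/2$. The \emph{position} of a site $x$ is the point
$\hat x\in V^{ks}$ with
\[
\hat x_{a,j}=x_{a,j}+\eta\,r_{a}(x)\,w .
\]
Distinct sites have distinct positions, since they receive the same shift in
the first layer in which they differ.

For $v\in V^{k}$ write $\|v\|^{2}=\sum_{j}|v_{j}|^{2}$. Let $K$ be a constant
such that $\ell(v)^{2}\le K\|v\|^{2}$ for all $v$. Let $B$ be $k$ times the
square of the covering radius of $L_{0}$. Fix $\theta>0$, and then
$\varepsilon>0$, so small that
\begin{equation}\label{eq:constants}
\theta K\le\tfrac12,\qquad \varepsilon\le\tfrac12,\qquad
4\theta KB+2B\varepsilon\le\beta,\qquad 2B\varepsilon<\theta .
\end{equation}
The quadratic form $Q(v)=\|v\|^{2}-\theta\ell(v)^{2}$ satisfies
$\frac12\|v\|^{2}\le Q(v)\le\|v\|^{2}$. We give $V^{ks}$ the Euclidean metric
whose squared norm is
\[
\sum_{a=1}^{s}\varepsilon^{a}\,Q(v_{a}).
\]
Two sites are called neighbors if their positions are neighbors in
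$\hat X=\{\hat x:x\in X\}$ for this metric. Because $\varepsilon$ is small, a
nearest site is almost optimal in each layer separately.

\begin{lemma}\label{lemma:layer}
Let $\hat x$ be a nearest point of $\hat X$ to $p$, let $a\in[s]$, and put
$v=\hat x_{a}-p_{a}$.
\begin{enumerate}[(i)]
\item If $x'_{a}$ is admissible after $x_{1},\dots,x_{a-1}$, then
$Q(v)\le Q(v+x'_{a}-x_{a})+2B\varepsilon$.
\item The block $v_{j}$ is $\beta$-short for $L$ if $j$ is fine for $x$, and
it is $\beta$-short for $L_{0}$ if $j$ is coarse.
\end{enumerate}
\end{lemma}
\begin{proof}
In any layer, the shift depends only on the earlier layers, and the
admissible values contain a coset of $L_{0}^{k}$. We can therefore extend
$x_{1},\dots,x_{a-1},x'_{a}$, one layer at a time, to a site $x'$ with
$Q(\hat x'_{b}-p_{b})\le B$ for all $b>a$. The sites $x$ and $x'$ have the
same positions before layer $a$ and the same shift in layer $a$. Comparing
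their distances to $p$, and using $Q\ge0$, we get
\[
\varepsilon^{a}Q(v)\le\varepsilon^{a}Q(v+x'_{a}-x_{a})+B\sum_{b>a}\varepsilon^{b}.
\]
This proves (i).

Some admissible $x'_{a}$ satisfies $Q(v+x'_{a}-x_{a})\le B$. So (i) gives
$Q(v)\le2B$, and hence $\theta\ell(v)^{2}\le4\theta KB$. Now let $g\in L$ if
$j$ is fine, and let $g\in L_{0}$ if $j$ is coarse. Subtracting $g$ from
block $j$ of $x_{a}$ gives an admissible value. By (i),
\[
|v_{j}|^{2}\le|v_{j}-g|^{2}+\theta\ell(v)^{2}+2B\varepsilon
\le|v_{j}-g|^{2}+\beta. \qedhere
\]
\end{proof}

We can now restrict the one-ring of a site. The term $-\theta\ell^{2}$ was
put into the metric for the sake of part (ii) below, which says that
neighbors receive different colors as soon as they separate.

\begin{proposition}[Edge Conditions]\label{prop:edges}
Let $x\ne y$ be neighboring sites, and let $a^{*}$ be the first layer in
which they differ.
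\begin{enumerate}[(i)]
\item For all $a$ and $j$, $\osc(x_{a,j}-y_{a,j})\le2$.
\item The index $a^{*}$ is the least $a$ with
$\ell(x_{a})\not\equiv\ell(y_{a})\pmod P$. Consequently
$r_{a}(x)\ne r_{a}(y)$ for all $a>a^{*}$.
\item Let $a>a^{*}$, let $J=J(r_{a}(x))$ and $J'=J(r_{a}(y))$, and let
$\sigma=\pm1$ be the sign of $r_{a}(x)-r_{a}(y)$. Then
\[
\sigma\,(x_{a,j}-y_{a,j})\in
\begin{cases}
C & \text{if $j$ is in neither $J$ nor $J'$,}\\
E & \text{if $j$ is in exactly one of them,}\\
F & \text{if $j$ is in both.}
\end{cases}
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $p$ be a point to which $\hat x$ and $\hat y$ are both nearest. For any
$a$ and $j$, Lemma~\ref{lemma:layer}(ii) applies to $\hat x_{a,j}-p_{a,j}$
and to $\hat y_{a,j}-p_{a,j}$. The difference of these two vectors is
\[
(x_{a,j}-y_{a,j})+tw,\qquad t=\eta\,\bigl(r_{a}(x)-r_{a}(y)\bigr),
\]
and $|t|\le10^{-4}$. So (i) follows from Proposition~\ref{prop:overlap}(i).

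For (ii), let $a=a^{*}$. The two sites have the same admissible set and the
same shift in this layer. Put $\delta_{j}=f(y_{a,j}-x_{a,j})$. By (i)
and~\eqref{eq:f}, the integers $\delta_{j}$ are not all zero, and
$|\delta_{j}|<3^{15}$. We claim that no two of them have opposite signs.

Suppose otherwise, and exchange the blocks $x_{a,j}$ and $y_{a,j}$ for every
$j$ with $\delta_{j}<0$. The resulting layers $x'_{a}$ and $y'_{a}$ are
admissible, because the admissible set is a product. Let $v_{x},v_{y}$ be the
vectors $\hat x_{a}-p_{a}$, $\hat y_{a}-p_{a}$, and let $v'_{x},v'_{y}$ be the
corresponding vectors after the exchange. The exchange does not alter
$\|v_{x}\|^{2}+\|v_{y}\|^{2}$ or $\ell(v_{x})+\ell(v_{y})$. It changes
$\ell(v_{y})-\ell(v_{x})$ from $\sum\delta_{j}$ to $\sum|\delta_{j}|$. Hence
\[
Q(v_{x})+Q(v_{y})-Q(v'_{x})-Q(v'_{y})
=\frac{\theta}{2}\Bigl[\Bigl(\sum_{j}|\delta_{j}|\Bigr)^{2}
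 -\Bigl(\sum_{j}\delta_{j}\Bigr)^{2}\Bigr]\ge2\theta .
\]
By Lemma~\ref{lemma:layer}(i) the left side is at most $4B\varepsilon$. This
contradicts~\eqref{eq:constants} and proves the claim. It follows that
\[
0<|\ell(y_{a})-\ell(x_{a})|=\sum_{j}|\delta_{j}|<3^{15}k=P .
\]
Since the earlier layers of $x$ and $y$ coincide, (ii) follows.

For (iii), we may assume by symmetry that $\sigma=1$. Then $t\ge\eta>\beta$,
and the three cases are parts (iii), (ii), and (iv) of
Proposition~\ref{prop:overlap}.
\end{proof}

\section{Applications to the Torus}
\label{sec:torus}

It remains to pass to a quotient. The following standard criterion reduces
this to a property of one-rings.

\begin{lemma}[One-Ring Criterion]\label{lemma:onering}
Let $Y\subset\RR^{n}$ be $\Lambda$-periodic. Suppose that no one-ring contains
two distinct points that are congruent modulo $\Lambda$. Then $Y$ has a
$\Lambda$-invariant Delaunay triangulation whose quotient is a simplicial
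complex triangulating $\RR^{n}/\Lambda$ with vertex set $Y/\Lambda$.
\end{lemma}
\begin{proof}
The vertices of a Delaunay cell are pairwise neighbors, so they are distinct
modulo $\Lambda$. A linear order on $Y/\Lambda$ therefore orders the vertices
of every cell. Triangulate the cells by induction on dimension, coning the
first vertex of a cell over the triangulated facets that do not contain it.
These pulling triangulations agree on common faces~\cite{DeRaSa2010}, and the
result is $\Lambda$-invariant.

Suppose that two simplices have the same vertices modulo $\Lambda$. Translate
one of them by an element of $\Lambda$ so that they share a vertex $y$. All
their vertices now lie in the one-ring of $y$, so the two simplices coincide.
Thus the $\Lambda$-orbits of simplices correspond bijectively to the faces of
a simplicial complex on $Y/\Lambda$. The natural map from this complex to
$\RR^{n}/\Lambda$ is a continuous bijection of compact Hausdorff spaces, hence
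a homeomorphism.
\end{proof}

We define $\Lambda$ as the set of all $\lambda\in L^{ks}$ that satisfy the
five conditions below. Recall that $\lambda_{0}=\lambda_{s+1}=0$. The first
two conditions are
\begin{align}
\ell(\lambda_{a})&\equiv0\pmod P &&(1\le a\le s), \tag{L1}\\
z(\lambda_{a-1,j})&\equiv2^{11}\tau(\lambda_{a,j})\pmod{2^{15}}
 &&(1\le a\le s+1,\ j\in[k]). \tag{L2}
\end{align}
On the subgroup where (L2) holds, the formulas
\[
u_{a}(\lambda)=\Bigl(\frac{z(\lambda_{a,j})-2^{11}\tau(\lambda_{a+1,j})}{2^{15}}\Bigr)_{j\in[k]},
\qquad
\tau_{a}(\lambda)=\bigl(\tau(\lambda_{a,j})\bigr)_{j\in[k]}
\]
define homomorphisms to $\ZZ^{k}$. The remaining conditions are
\begin{align}
Hu_{a}(\lambda)&\equiv0\pmod2,\qquad H'u_{a}(\lambda)\equiv0\pmod4
 &&(1\le a\le s), \tag{L3}\\
H'\tau_{a}(\lambda)&\equiv0\pmod{16} &&(1\le a\le s), \tag{L4}\\
\lambda_{1}+\dots+\lambda_{s}&\in5L^{k}. \tag{L5}
\end{align}
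Each condition defines the kernel of a homomorphism to a finite group. As
$H'$ is made of rows of $H$, the group for (L3) has order
$2^{\nu_{1}+\nu_{2}}$ in each layer. So $\Lambda$ is a lattice of full rank,
and
\begin{equation}\label{eq:index}
[L^{ks}:\Lambda]\le P^{s}\cdot2^{15k(s+1)}\cdot2^{s(\nu_{1}+\nu_{2})}
 \cdot2^{4s\nu_{2}}\cdot5^{15k}.
\end{equation}

Condition (L2) does two jobs at the cost of one. It makes the coarse tilings
periodic, and it also records $z$ modulo $2^{15}$ in the preceding layer. The
next proof uses it in both ways.

\begin{proposition}\label{prop:inject}
The set $\hat X$ is $\Lambda$-periodic, and none of its one-rings contains two
distinct points that are congruent modulo $\Lambda$.
\end{proposition}
\begin{proof}
Let $\lambda\in\Lambda$. By (L1), adding $\lambda$ to a point changes none of
its colors. By (L2), $z(\lambda_{a-1,j})/2^{11}$ is an integer congruent to
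$\tau(\lambda_{a,j})$ modulo $16$. Adding $\lambda$ therefore changes the two
sides of~\eqref{eq:site} by the same amount modulo $16$. Hence $X$ is
invariant, and the position of $x+\lambda$ is $\hat x+\lambda$. This proves
periodicity.

Now let $y$ and $y'=y+\lambda$ be neighbors of a site $x$, and suppose that
$\lambda\in\Lambda$ is not zero. By (L1),
$\ell(y_{a})\equiv\ell(y'_{a})\pmod P$ for every $a$. If one of $y,y'$ were
equal to $x$, then the other would contradict Proposition~\ref{prop:edges}(ii).
So both differ from $x$. By the same statement, both first differ from $x$ in
the same layer $a^{*}$. In particular $\lambda_{b}=0$ for $b<a^{*}$. Let $a$ be
the last layer with $\lambda_{a}\ne0$, so that $a\ge a^{*}$. For each $j$ we
have
\[
\lambda_{a,j}=(x_{a,j}-y_{a,j})-(x_{a,j}-y'_{a,j}).
\]

Suppose first that $a=a^{*}$. Then $\lambda_{a}$ is the only nonzero layer, so
$\lambda_{a}\in5L^{k}$ by (L5). A nonzero vector of $5L$ has oscillation at
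least $5$, whereas $\osc\lambda_{a,j}\le4$ by
Proposition~\ref{prop:edges}(i). Thus $\lambda_{a}=0$, a contradiction.

Suppose next that $a>a^{*}$. The sites $y$ and $y'$ have the same color in
layer $a$, and it differs from the color of $x$. So
Proposition~\ref{prop:edges}(iii) applies to both edges with the same $J$,
$J'$, and $\sigma$. Hence $\sigma\lambda_{a,j}$ is a difference of two members
of $C$, of $E$, or of $F$, according as $j$ lies in none, one, or both of $J$
and $J'$. Write $u=u_{a}(\lambda)\in\ZZ^{k}$. Since $\lambda_{a+1}=0$, we have
\[
z(\lambda_{a,j})=2^{15}u_{j}.
\]
We treat the three kinds of blocks in turn, using Lemma~\ref{lemma:labels}.

If $j\notin J\cup J'$, then $|u_{j}|<1$. So $u_{j}=0$ and $\lambda_{a,j}=0$.
Thus $u$ is supported on $J\cup J'$. By (L3) and
Lemma~\ref{lemma:patterns}(ii), every entry of $u$ is even.

If $j$ lies in exactly one of $J$ and $J'$, then $|u_{j}|<2$. So again
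$u_{j}=0$ and $\lambda_{a,j}=0$. Thus both $u$ and $\tau_{a}(\lambda)$ are
supported on $J\cap J'$. By (L3), (L4), and Lemma~\ref{lemma:patterns}(iii),
we get $u\equiv0\pmod4$ and $\tau_{a}(\lambda)\equiv0\pmod{16}$.

If $j\in J\cap J'$, then $|u_{j}|<3$, so $u_{j}=0$. Now $z(\lambda_{a,j})=0$
and $\tau(\lambda_{a,j})\equiv0\pmod{16}$, and Lemma~\ref{lemma:labels}(ii)
gives $\lambda_{a,j}=0$.

We have shown that $\lambda_{a}=0$, again a contradiction.
\end{proof}

\begin{proposition}\label{prop:count}
The number $N=|\hat X/\Lambda|$ satisfies
\[
\log_{2}N\le\frac{59}{4}\,ks+10\gamma ks+50k+s\,(12\log_{2}R+\log_{2}P+6).
\]
\end{proposition}
\begin{proof}
Let $T$ be a positive multiple of $2^{15}P$ such that
$\Gamma=TL^{ks}\subseteq\Lambda$. The colors and the
conditions~\eqref{eq:site} depend only on the class of $x$ modulo $\Gamma$.
Given the earlier layers, the proportion of the classes in $L^{k}/TL^{k}$ that
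are admissible in layer $a$ is $16^{-|J(r_{a})|}$. By
Lemma~\ref{lemma:patterns}(i) this is at most $2^{-(1-4\gamma)k}$. Hence
\[
|X/\Gamma|\le[L^{ks}:\Gamma]\;2^{-(1-4\gamma)ks}.
\]
The group $\Lambda/\Gamma$ acts freely on $X/\Gamma$, so
$N\le[L^{ks}:\Lambda]\,2^{-(1-4\gamma)ks}$. Now use~\eqref{eq:index}, together
with
\[
\nu_{1}+5\nu_{2}\le(\tfrac34+6\gamma)k+12\log_{2}R+6
\qquad\text{and}\qquad 15(1+\log_{2}5)<50 .
\]
The coefficient of $ks$ is $15+\frac34-1+10\gamma=\frac{59}{4}+10\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If a $\Lambda$-periodic set $Y$ satisfies the hypothesis of
Lemma~\ref{lemma:onering}, then so does $Y\times\ZZ$ with the product metric
and the period lattice $\Lambda\times3\ZZ$. Indeed, a neighbor of $(y,i)$ has
the form $(y',i')$, where $y'$ is a neighbor of $y$ and $|i-i'|\le1$. So a
dimension can be added at the cost of a factor $3$. In particular $3^{n}$
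vertices always suffice, and we may assume that $n$ is large.

Take $s=\lfloor n^{1/4}\rfloor$ and $k=\lfloor n/(15s)\rfloor$. Then
$\log R=O(n^{1/4}\log n)$ and $\gamma=O(n^{-1/4}\sqrt{\log n}\,)$. By
Proposition~\ref{prop:inject}, the set $\hat X$ satisfies the hypothesis of
Lemma~\ref{lemma:onering} in dimension $15ks\le n$. By
Proposition~\ref{prop:count},
\[
\log_{2}N\le\frac{59}{60}\,n+O\bigl(n^{3/4}\sqrt{\log n}\,\bigr).
\]
Fewer than $15s$ dimensions remain to be added, and their cost is absorbed by
the error term. Lemma~\ref{lemma:onering} now gives the triangulation.
Finally, $2^{59/60}=1.977\ldots<1.98$.
\end{proof}

\begin{remark}
The choice of one quarter can be read off from the count. If a proportion
$\delta$ of the blocks is coarse, then the main term per block is
$15+(2\delta-\delta^{2})+5\delta^{2}-4\delta=15-2\delta+4\delta^{2}$. This is
least at $\delta=1/4$. The value $\delta=0$ gives $2^{n+o(n)}$, the order of
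the K\"uhnel--Lassmann bound.
\end{remark}

All flat tori of the same dimension are affinely equivalent, so every one of
them has a rectilinear triangulation of the size given in
Theorem~\ref{thm:main}. Lifting to the universal cover gives a statement about
Euclidean space.

\begin{corollary}\label{cor:degree}
For all sufficiently large $n$, there is a periodic point set in $\RR^{n}$
with a periodic Delaunay triangulation in which every vertex is incident to
fewer than $1.98^{n}$ edges.
\end{corollary}
\begin{proof}
The neighbors of a vertex are distinct modulo the period lattice, and there
are fewer than $1.98^{n}$ classes.
\end{proof}

\section{Conclusions}
\label{sec:conclusion}

We have shown that the K\"uhnel--Lassmann triangulation of the $n$-torus is
not vertex-minimal when $n$ is large, and that it misses the minimum by an
exponential factor. The smaller triangulations are not topologically wild.
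They are Delaunay triangulations of flat tori, and the only geometric input is
the margin by which the circumcenters of one Coxeter mesh lie inside their
simplices.

The growth rate of $\mu(n)$ is not determined here. Products of triangulations
give $\mu(n+n')\le\mu(n)\mu(n')$, so the limit of $\mu(n)^{1/n}$ exists, and
Theorem~\ref{thm:main} shows that it is at most $2^{59/60}$. What is its value?
We do not expect our exponent to be the best possible. For example, the checks
(L3) and (L4) spend more on a block that is coarse at both ends of an edge than
a count of the overlaps requires. Is there a well-centered mesh, or a family of
more than two aligned tilings, that gives a much larger saving?

Our estimates improve on $2^{n+1}-1$ only in very high dimensions, and they say
nothing about small ones. What is the least $n$ for which $\mu(n)<2^{n+1}-1$?
By~\cite{LeLiNe2026} it is at least $4$. The point sets used here are also far
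from being lattices. Can a rectilinear triangulation of a torus have fewer than
$2^{n+1}-1$ vertices if translations act transitively on its vertices?

\end{document}
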